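\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\om}{\omega}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{Uniqueness of symplectic structures on $S^1\times M^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen and Matveyev conjectured that, up to diffeomorphism and deformation, every symplectic form on the product of a circle with a three-manifold comes from a fibration of the three-manifold. We prove this for hyperbolic and Sol manifolds with first Betti number one. It follows that cohomologous symplectic forms on these products are diffeomorphic. They appear to be the first closed four-manifolds, other than the rational and ruled ones, whose symplectic forms have been classified. They include torus bundles over the torus with vanishing first Chern class.
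\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $\tau\colon M\to S^1$ be a fibration of a closed oriented 3--manifold, and let $\sigma$ be a closed 2--form on $M$ which is an area form on each fiber. Write $s$ for the first coordinate on $X=S^1\times M$. Following Thurston \cite{Th}, we obtain the \emph{canonical} symplectic forms
$$a\,ds\wedge d\tau+b\,\sigma,\qquad ab\neq0 .$$

Chen and Matveyev \cite{CM} conjectured a converse in two parts: if $S^1\times M$ is symplectic, then $M$ fibers, and the form is canonical up to diffeomorphism and deformation. They proved this for forms compatible with a Lefschetz fibration. Friedl and Vidussi \cite{FV} proved the first part in general. The second part has been known only for forms with extra structure, such as a compatible fibration or an invariance under the circle \cite{HW}.

The second part is a case of the basic uniqueness question in dimension four \cite{Do,Sa}: \emph{are cohomologous symplectic forms on a closed 4--manifold diffeomorphic?} The answer is yes for rational and ruled manifolds, by work of Gromov, McDuff, Taubes, Lalonde--McDuff and Li--Liu (see \cite{Sa}). I know of no other closed symplectic 4--manifold for which it has been decided. For forms of K\"ahler type see \cite{LN}.

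\begin{thm}\label{main}
Let $M$ be a closed oriented 3--manifold with $b_1(M)=1$ which fibers over the circle with pseudo-Anosov or Anosov monodromy. Let $\om$ be any symplectic form on $X=S^1\times M$. Then:
\begin{enumerate}
\item There is a diffeomorphism $h$ of $X$, homotopic to the identity, such that $h^*\om$ is a canonical form.
\item Every symplectic form on $X$ cohomologous to $\om$ is diffeomorphic to $\om$.
\end{enumerate}
\end{thm}

\noindent{\bf Remarks.}
(1) Together with \cite{FV}, this proves the conjecture for every closed oriented hyperbolic or Sol manifold with $b_1=1$.

(2) For Anosov monodromy, $X$ is a torus bundle over the torus with $c_1=0$. So we obtain a uniqueness theorem for a family of symplectic Calabi--Yau 4--manifolds.

(3) We do not claim that $\om$ is isotopic to a canonical form. On the 4--torus there are cohomologous forms which are diffeomorphic but not isotopic \cite{T4}.

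(4) The conjecture remains open for $b_1(M)>1$ and for periodic or reducible monodromy. In particular, it remains open for $T^4$.

\medskip
We deform $\om$ until the theorem of Chen and Matveyev applies. The method is to enlarge a region on which $\om$ is invariant under a circle action. Such a region is a \emph{slab} $S^1\times I\times S$, where $S$ is a surface with boundary.

There are three steps. First, the closed orbits of the monodromy force holomorphic tori to exist, and near returns of one long torus give an initial slab. Second, we enlarge the slab until $S$ has at least the genus of the fiber. Third, we use the slab to perform surgeries which turn $X$ into a ruled surface, and carry the ruling back.

The main ingredient is the Lemma on Closing Gaps (Lemma \ref{gap}). It moves one family of Lagrangian tori once around the base circle relative to another. The only obstacles are finitely many holomorphic annuli. We shrink them to circles, and they become the crossings of a new surface $S$. The lemma is a relative form of the inflation of Lalonde and McDuff \cite{LM,M2}, carried out with Taubes's averages over families of curves \cite{T2}. It requires $b^+=1$, which is the reason for the hypothesis on $b_1(M)$.

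Section 2 collects known results. Section 3 constructs and enlarges the slab. Section 4 completes the proof.

\section{Recollections}

Homology has rational coefficients unless stated otherwise, and a \emph{deformation} is a path of symplectic forms. Let $\Sigma$ be the fiber and $g$ its genus. We also write $s$ for the class of the circle factor.

Since $b_2(X)=2$, we may rescale $\om$ and choose orientations so that $\om$ is cohomologous to a canonical form $\om_0=ds\wedge d\tau+\sigma$. Let $F=[\Sigma]$, and let $T$ be the class of $S^1\times\gamma$, where $\int_\gamma d\tau=1$. Then
$$T^2=F^2=0,\qquad T\cdot F=1,\qquad \om(T)=1,\qquad K=(2g-2)T,$$
the last by Theorem \ref{gr}(a) below. After a deformation we always rescale so that $\om(T)=1$. Let $\hat X$ be the infinite cyclic cover defined by $\tau$, and $t$ its positive deck transformation. We identify $H_1(\hat X)/\Q s$ with $H_1(\Sigma)$.

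\subsection{Gromov invariants and ruled surfaces}

The following are consequences of the equivalence of the Seiberg--Witten and Gromov invariants. See \cite{T1}, \cite[Theorem 2.9 and Lemma 3.3]{LL}, \cite{M2} and \cite{Sa}.

\begin{thm}\label{gr}
Consider a closed minimal symplectic 4--manifold.
\begin{enumerate}
\item[(a)] Cohomologous symplectic forms have the same canonical $Spin^c$ structure, and hence the same Gromov invariants up to sign.
\item[(b)] Suppose that $b^+=1$ and $b_1=2$. Let $A$ be a class with $\om(K-A)<0$ and $k=\frac12(A^2-K\cdot A)\ge2$. Count the curves in class $A$ which pass through $k-1$ points and meet two loops forming a basis of $H_1(\,\cdot\,;\Z)/\mathrm{torsion}$. The signed count is $\pm1$.
\item[(c)] If $b^+=1$, cohomologous forms which are joined by a deformation are isotopic.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{M1,Liu,OO}]\label{ruled}
A closed connected symplectic 4--manifold which has $K\cdot\om<0$, or which contains a symplectic sphere of square zero, is rational or a blow-up of a ruled surface. An $S^2$--bundle over a surface of positive genus is fibered by holomorphic spheres for every tame almost complex structure.
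\end{thm}

We also use symplectic sums \cite{Go} and Luttinger surgery \cite{ADK}. Both can be performed in families. Luttinger surgery preserves the Euler characteristic, the signature and $K\cdot\om$ \cite{HL}.

\subsection{Stretching the neck}\label{neck}

Let $L$ be a disjoint union of Lagrangian tori. Near each we take coordinates in which $\om=ds\wedge d\tau+dx\wedge dy$ and $L=\{\tau=y=0\}$. Off $L$ put
$$J\partial_s=\rho\,\partial_\tau,\qquad J\partial_x=\rho\,\partial_y,\qquad\rho=(\tau^2+y^2)^{1/2}.$$
This structure is cylindrical, and the annuli on which $x,y$ are constant are holomorphic. Under neck stretching, closed curves converge to buildings whose top level consists of punctured curves in the complement of $L$, asymptotic to closed geodesics \cite{BEHWZ,DGI}.

An end is \emph{vertical} if its geodesic is a multiple of an $s$--circle. The $x$--coordinate of that circle is the \emph{position} of the end. We need the following facts. They are the Morse--Bott form of Siefring's intersection theory \cite{Si}, \cite[\S4]{W}, applied to this model.

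\begin{itemize}
\item[(N1)] For curves $u,v$ with vertical ends, let $u\cdot v$ be their intersection number after the ends have been slid to distinct positions. If $u$ and $v$ are distinct and simple, then $u\cdot v\ge0$. Equality holds only if they are disjoint and have no asymptotic orbit in common.
\item[(N2)] A simple curve $u$ with vertical ends has index $-\chi(u)+2c_1(u)$, where $c_1$ is taken relative to the coordinate frame. Moreover $c_1(u)\le\chi(u)+u\cdot u$, with equality only if $u$ is embedded and its ends are simple.
\item[(N3)] A curve in a lower level whose ends are all vertical covers a cylinder on which $x,y$ are constant. So all its ends have the same position.
\end{itemize}

The strictness in (N1) and (N2) holds because the asymptotic eigenfunctions of winding zero are the translations in $x$ and $y$, and neither decays at a negative end. For (N3), note that such a curve is disjoint from every cylinder at another position.

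For generic $J$, moduli spaces of simple curves are regular, and evaluation maps at marked points and at ends are transverse to given conditions \cite{CiM,DGI}. It suffices to perturb $J$ on an open set which each of the curves meets.

\subsection{The suspension flow}

Let $\tilde M=\R^2\times\R$ be the universal cover, with second coordinate $\tau$. A path in $\tilde M$ is \emph{steady} if it is Lipschitz and $\tau$ grows linearly along it, up to bounded error. The first three of the following facts are standard; see \cite{FLP}.

\begin{itemize}
\item[(P1)] A simple nonsingular closed orbit has index $\pm1$ and is not freely homotopic to any other closed orbit. Its class $\gamma$ generates the centralizer of each nontrivial power of $\gamma$.
\item[(P2)] Two steady paths invariant under the same element stay a bounded distance apart, and the bound depends only on their constants. This is the Morse lemma in $\mathbb H^3$, or linear shadowing in Sol. Steady paths invariant under elements with no common power diverge as $\tau\to\infty$.
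\item[(P3)] A Markov partition gives a graph mapping to $M$, each edge of which raises $\tau$ by one. Its directed loops are homotopic to closed orbits. At a base vertex there are directed loops of every large length. They map onto every finite quotient of $\pi_1M$, because the flow is transitive on every finite cover. A directed loop of large prime length gives a simple nonsingular orbit, unless it repeats a single edge.
\item[(P4)] The group $\pi_1M$ is conjugacy separable \cite{HWZ}.
\end{itemize}

\section{Preparations for the proof}

\subsection{Slabs}

\begin{definition}
A \emph{slab} over a compact surface $S$ with boundary is an embedded $S^1\times I\times S$ on which $\om=ds\wedge d\tau+\sigma$. Here $\tau\in I$, and $\sigma$ is a closed form on $I\times S$ which is an area form on each level. The slab is \emph{straight} if $\sigma$ is pulled back from $S$. A subset is \emph{vertical} if it is a union of annuli $S^1\times I'\times\{p\}$.
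\end{definition}

Flowing along the kernel of $\sigma$ makes a thinner slab straight. Each simple closed curve $c\subset S$ and each height $h$ give a Lagrangian torus $S^1\times\{h\}\times c$. Luttinger surgery on this torus reglues the slab by a Dehn twist along $c$.

The next lemma is a version of Thurston's construction.

\begin{lem}\label{collar}
Let $W\cong\Sigma'\times S^1$ be a hypersurface whose fibers $\Sigma'$ are closed symplectic surfaces. Suppose that $[\om|_W]$ is pulled back from $\Sigma'$. Then a deformation supported in a collar makes $\om$ a product near $W$.

The construction works in families, and it keeps a given symplectic section of the collar symplectic. If the fibers are tori which are vertical in a slab, then the slab remains a slab and only its form $\sigma$ changes.
\end{lem}

\begin{proof}
Extend the fibration to $\pi\colon\Sigma'\times(\text{annulus})\to\text{annulus}$, and write $\om=\om_{\Sigma'}+d\beta$. Let $\chi$ be a cutoff on the annulus, and let $\alpha\geq0$ be a compactly supported 2--form there which is positive on the support of $\chi$. For $u\in[0,1]$ the forms
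$$\om-u\,d(\chi\beta)+C\pi^*\alpha$$
are positive on the fibers. For large $C$ they are symplectic and positive on the section. First increase $C$, and then increase $u$.

For the last assertion, choose $\om_{\Sigma'}$ equal to $ds\wedge d\tau$ in the slab, with the same area as $\om$ on each remaining annulus of a fiber. Then $\beta$ can be chosen so that in the slab it is pulled back from $I\times S$.
\end{proof}

On a compact part of a slab, let $J_N$ be the product of a complex structure on $S$ with the structure for which $s+iN\tau$ is holomorphic. For large $N$ it is tamed by $\om$.

\begin{lem}\label{long}
Let $C$ be a closed curve, holomorphic for a tame extension of $J_N$. Let $l(h)$ be the length of the projection to $S$ of its slice at height $h$ in this part of the slab. Then $\int l(h)\,dh=O(N^{-1/2}\om(C))$.
\end{lem}

\begin{proof}
Let $\pi$ be the projection to $S$. On this part of $C$ we have $\int|d\pi|^2=O(\om(C))$ and $\int|d\tau|^2=N^{-1}\int ds\wedge d\tau=O(\om(C)/N)$. Apply the coarea formula and the Cauchy--Schwarz inequality.
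\end{proof}

A regular height at which $l(h)$ is small will be called \emph{good}. For large $N$, any prescribed interval contains a good height.

\subsection{Holomorphic tori}

In this subsection and the next, $J$ is a fixed generic $\om$--compatible structure on $X$.

\begin{lem}\label{tori}
For each simple nonsingular closed orbit $\gamma$ there is an embedded $J$--holomorphic torus with fundamental group $\langle s,\gamma\rangle$. Any two of these tori are disjoint or equal.
\end{lem}

\begin{proof}
Let $n$ be the period of $\gamma$. The index and adjunction formulas show that simple curves have nonnegative square, since the intersection form is even. By the light cone lemma, each component of a curve in class $nT$ therefore lies in a multiple of $T$. As $X$ is aspherical, adjunction shows that these components cover disjoint embedded tori.

Tori of area at most $n$ lie in finitely many homotopy classes. So finitely many conjugacy classes of $\pi_1M$ with $\tau=n$ are carried by such tori or by closed orbits. By (P4), there is a finite index subgroup $\Gamma\subset\pi_1\Sigma$, normal in $\pi_1M$, modulo which $\gamma$ is conjugate to none of the other classes.

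Let $M'$ be the cover with group $\Gamma\langle\gamma\rangle$. All fixed points of its monodromy lie over $\gamma$ and have the same index, so the Lefschetz number is nonzero. For the lift of $\om_0$, this number is the sum of the Gromov invariants of the classes $S^1\times(\text{orbit of period one})$ \cite{IP}. By Theorem \ref{gr}(a), one of these classes contains a curve for the lift of $J$.

Each component of that curve covers one of the tori above, and so has positive degree over the base $T^2$ of $S^1\times M'$. The total degree is one. Hence the curve is a single torus, with group $\langle s,\gamma'\rangle$ for some $\gamma'\in\Gamma\gamma$. By the choice of $\Gamma$, the element $\gamma'$ is conjugate to $\gamma$. Since $\gamma$ is primitive, the torus embeds in $X$.
\end{proof}

These tori lift to properly embedded cylinders in $S^1\times\tilde M$, which we parametrize conformally by $S^1\times\R$.

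\begin{lem}\label{bounds}
The cylinders have uniformly bounded derivatives, and they project to bounded neighborhoods of steady paths with uniform constants. Their limits are properly embedded cylinders, and any two limits are disjoint or equal.
\end{lem}

\begin{proof}
Let $a(h)$ be the area of a cylinder between heights $0$ and $h$, and let $l(h)$ be the length of its slice at height $h$. The form $\om-\om_0$ has a bounded primitive. The integral of a primitive of $\sigma$ over a closed curve in a level of $\tilde M$ is at most quadratic in the length. So Stokes' theorem gives
$$a(h)=h+E(h)+\mathrm{const},\qquad |E|\le C(l+l^2),$$
where $E$ is periodic and $C$ is uniform.

The coarea formula gives $E'\ge l/C-1$. Thus $E$ is increasing wherever $|E|$ exceeds a uniform constant. A periodic function with this property is bounded by that constant. So the area between heights $h$ and $h+1$ is uniformly bounded.

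Each unit interval of heights therefore contains a slice of bounded length, and this slice has a component essential in the cylinder. Choose such circles at large but bounded spacing. By Stokes' theorem they occur in the order of their heights and cut the cylinder into annuli of bounded area.

The moduli of these annuli are bounded above, because loops in the class $s$ have a definite length. They are bounded below, because $\tau$ changes by at least one across each annulus. Hence the energy is uniformly bounded on conformal subcylinders of unit length. There are no spheres, so the derivatives are bounded, and $\tau$ grows linearly.

A limit is simple, because $s$ is primitive. The remaining assertions follow from positivity of intersections.
\end{proof}

\subsection{The first slab}

\begin{lem}\label{first}
After a deformation of $\om$, there is a symplectic torus $R\subset X$ in a class $nT$, with $n\ge2$, with the following properties.
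\begin{enumerate}
\item It has a tube $S^1\times\R/n\Z\times D^2$ on which $\om$ is the sum of $ds\wedge d\tau$ and an area form.
\item There are disjoint straight slabs over discs, centered at integer values of $\tau$, each meeting the tube in several vertical pieces.
\item The arcs in these discs which join strands of $R$ generate $H_1(\hat X,\hat R)$ as a $\Q[t^{\pm1}]$--module. Here $\hat R$ is the preimage of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
\step{Choice of the torus.}
Choose $e$ so that the $e$th power of the monodromy on $H_1(\Sigma)$ has no root of unity other than $1$ as an eigenvalue. Choose directed loops $y_1,\dots,y_r$, of lengths divisible by $e$, which generate the subgroup $H_1(\Sigma;\Z)\rtimes e\Z$ of $\pi_1M/[\pi_1\Sigma,\pi_1\Sigma]$. They exist by (P3), because subgroups of polycyclic groups are separable. For large $N$ put
$$\gamma=y_1^N\cdots y_r^Nv,\qquad w_j=y_1^N\cdots y_{j-1}^N,$$
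where the directed loop $v$ makes the length $n$ prime. Let $R$ be the torus given by Lemma \ref{tori}, and let $Z$ be its $\gamma$--invariant lift.

By (P2), the cylinders $(w_jy_j^a)^{-1}Z$ with $0\le a\le N$ all meet a fixed compact set. By Lemma \ref{bounds}, after passing to a subsequence in $N$, two of them converge to the same cylinder $Z_j$. We call these two the \emph{selected} lifts. A short arc between them closes up along $R$ to a loop representing $w_jy_j^{m_j}w_j^{-1}$, with $0<m_j\le N$.

The images of the $Z_j$ in $X$ are disjoint or equal. We treat equal ones together, and then allow more than two selected lifts.

\step{Generation.}
Let $H\subset\pi_1M$ be the group carried by $R$ and the arcs. Since $n$ is prime, $\tau(H)=\Z$. So the preimage in $\hat X$ of this complex is connected. To prove (3), it remains to show that this preimage carries all of $H_1(\Sigma)$.

Suppose it does not. Then $H$ has cyclic image in $\Lambda\rtimes\Z$, where $\Lambda$ is the image of $H_1(\Sigma;\Z)$ in some irreducible quotient module. In that group, consecutive elements $w_jy_j^{m_j}w_j^{-1}$ have a common power. Conjugating by $w_{j+1}^{-1}$ shows that $y_j$ and $y_{j+1}$ have a common power.

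Now $t^e$ either is the identity on $\Lambda$ or has no root of unity as an eigenvalue. In both cases, elements of $\Lambda\rtimes e\Z$ outside $\Lambda$ with a common power generate a cyclic group. This contradicts the choice of the $y_j$.

\step{The strands near a limit cylinder.}
The \emph{flux} of a circle in the class $s$ is the area of an annulus joining it to a fixed such circle. It is defined modulo $\Z$. On the image of $Z_j$ choose an embedded circle of flux zero. Take a Darboux tube around it, with coordinates $(s,\tau,w)$, in which $Z_j=\{w=0\}$ and $w$ is complex linear on the normal bundle.

Let the tube be thin and $N$ large. By Lemma \ref{bounds} and positivity of intersections, the part of $R$ in the tube lies in disjoint graphs $w=w_i(s,\tau)$ of small slope, one on each of finitely many lifts. The graphs meeting a still thinner tube form a pure braid at $\tau=0$.

\begin{claim}
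This braid is a power of the full twist.
\end{claim}

Twist the coordinates so that the first two strands are unlinked. Suppose inductively that the first $m\geq2$ strands form a trivial braid. Their complement in the solid torus has group $G=F_m\times\Z$. Let $\pi$ be the group of the complement of the corresponding $m$ cylinders in $S^1\times\tilde M$.

By the Thom isomorphism, $G\to\pi$ is an isomorphism on $H_1$. Also, $H_2$ of the complement of the cylinders is generated by the boundary tori of the strands. By Stallings' theorem \cite{St}, $G$ and $\pi$ have the same nilpotent quotients.

By (P1) and (P2), distinct lifts diverge. So at a large height the slices of the first $m+1$ cylinders lie over disjoint discs in $\R^2$. The product of $S^1$ with the complement of these discs carries all of $H_1(\pi)$. Hence its circle factor is central in every nilpotent quotient of $\pi$.

Strand $m+1$ slides along its own cylinder to a loop homotopic to that circle. Its component in $F_m$ is therefore central in every nilpotent quotient of $F_m$, and so is trivial. This proves the claim.

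\medskip
Each $w_i$ vanishes either identically or nowhere, and satisfies $|\bar\partial w_i|\le C|w_i|$. The similarity principle and Harnack's inequality give
$$|dw_i|\le C|w_i|\log(1/|w_i|).$$
Extend the motion of the strands to a time-dependent vector field on the disc with the same bound. In time at most one, its flow carries the disc of radius $\delta$ into that of radius $\delta^\kappa$, where $\kappa>0$ is uniform.

Take a small arc through the selected strands which avoids the others. By the claim, the flow returns it to an isotopic arc. The isotopy can be performed in the disc of radius $\delta^\kappa$. For large $N$ we thus obtain a trivial disc bundle $V$ over $S^1\times(-\epsilon,\epsilon)$, close to $\{w=0\}$. It meets $R$ only in the selected strands, and these are constant sections.

\step{Straightening.}
Pull back $\om$ by a radial contraction in $w$ which is supported in the tube, has bounded derivative, and is linear near $V$. The graphs stay symplectic, since their slopes are small. On $V$ the form becomes $ds\wedge d\tau+\lambda\sigma'$, where $\sigma'$ is closed and positive on the discs, and $\lambda>0$ is as small as we wish.

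After a fiberwise change of coordinates, $\sigma'=\sigma_0+d\beta$ near the arcs. Here $\sigma_0$ is a fixed area form on the disc, and $\beta$ vanishes on the fibers. Subtract $\lambda\,d(\chi\beta)$ for a cutoff $\chi$. For small $\lambda$ this is a deformation which keeps $R$ symplectic, and it produces a straight slab. The slab contains a level of flux zero, at a height $O(\lambda)$.

Each slab frames $s$--circles of $R$ by pushing them towards another lift. Distinct lifts diverge, so this push-off has linking number zero with the original lift in $S^1\times\tilde M$. Thus all the framings agree. The symplectic neighborhood theorem now extends the coordinates to a tube around $R$.
\end{proof}

To make the surface of the slab connected, we temporarily change the manifold. Let $P$ be a sphere with $n$ holes, permuted cyclically by a rotation. Let $Q$ be the product of $S^1$ with the mapping torus of this rotation. Remove a thinner tube around $R$, leaving $X^\circ$, and form the symplectic sum
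$$X'=X^\circ\cup_\Pi Q,\qquad \Pi\cong T^3 .$$

The classes $ds$ and $d\tau$ extend to $X'$. By Mayer--Vietoris, $b_1(X')=b_2(X')=2$. There are again classes $T$ and $F$, with $F$ dual to $ds\wedge d\tau$, such that $T^2=F^2=K\cdot T=0$ and $T\cdot F=\om(T)=1$. In particular $X'$ is minimal and has $b^+=1$. Below, $X^*$ denotes either $X$ or $X'$.

\begin{definition}
A \emph{fenced slab} in $X^*$ is a straight slab over a connected surface $S$, together with a fibration of $\Pi$ by symplectic tori of class $nT$, called \emph{leaves}. We require that $\Pi$ meet the slab vertically over $n$ disjoint circles $\mu_1,\dots,\mu_n\subset S$, and that each leaf pass vertically over one point of each. A segment of a leaf between consecutive passages, closed up inside the slab, must have class $T$.
\end{definition}

The manifold $X'$ has a fenced slab, over the union of $P$, collars of its boundary, and the parts of the discs of Lemma \ref{first} outside $Q$. Given a fenced slab, we extend the leaves to a closed collar $\cR$ of $\Pi$, vertically in the slab.

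\subsection{Lemma on Closing Gaps}

Fix $A=F+aT$ with $a$ so large that Theorem \ref{gr}(b) applies and $k\ge10$. Let $G$ be the genus of an embedded curve in this class. Let $\gamma$ be a loop outside the slab and $\cR$ on which $d\tau$ has period one and $ds$ has period zero.

For generic $J$, the curves in class $A$ which pass through $k-1$ points and meet $\gamma$ form a compact 1--manifold. By Theorem \ref{gr}(b), this family crosses an $s$--circle algebraically once.

A curve $C$ defines an integer-valued function $\lambda_C$ on the $s$--circles of the slab which it misses. This function is defined up to an integer constant. The difference of two values is the intersection number of $C$ with an annulus $S^1\times(\text{path})$. The path does not matter, because Lagrangian tori are rationally null-homologous when $b^+=1$.

An average of $\lambda_C$ is then a function with values in $\R/\Z$, and it has nonzero degree on the family. So it takes every value. We call this the \emph{sweeping principle}. It applies equally to the median of an odd number of averages.

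\begin{lem}[Closing Gaps]\label{gap}
Let $X^*$ have a fenced slab over $S$. Let $\cU$ and $\cD$ be finite families of simple closed curves in $S$, each in general position, with all $\mu_j$ in $\cU$ and none in $\cD$. Place the curves at distinct heights near zero, with $\cD$ below $\cU$, to obtain disjoint Lagrangian tori.

After a small isotopy of the curves, there is a deformation of $\om$ which keeps the leaves of $\Pi$ symplectic, and there is a new fenced slab over a surface $S^+$, with the following properties.
\begin{enumerate}
\item Each torus is given by a curve at some height in the new slab. The order within each family is unchanged, but $\cD$ now lies above $\cU$. If both slabs are lifted to the cyclic cover so that the lifts of the tori of $\cU$ agree, then those of $\cD$ are moved by $t$.
\item Two curves of the same family have the same crossings in $S^+$ as in $S$.
\item If a curve belongs to both families, the old vertical hypersurface between its two tori is still fibered by symplectic annuli. It meets the new slab only in vertical collars of its two ends.
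\end{enumerate}
\end{lem}

\begin{proof}
Number the curves $c_1,\dots,c_r$ by height, so that $\cD=\{c_1,\dots,c_\ell\}$. Let $L_i$ be their tori, $h_i$ their heights, and $L=\bigcup L_i$. By inserting auxiliary curves we may assume the following.
\begin{itemize}
\item $c_\ell=c_{\ell+1}$, and all other consecutive curves cross.
\item A segment $B_r$ of a leaf of $\cR$ leaves the top of the slab over $c_r$ and next enters it over $c_1$.
\end{itemize}
For $i<r$, let $B_i$ be a vertical annulus from $L_i$ to $L_{i+1}$. The choices for $B_\ell$ fill a hypersurface, which we call the \emph{wall}. Put $h_i^*=h_i+1$ for $i\le\ell$, and $h_i^*=h_i$ otherwise. We perturb the curves so that they are also in general position with respect to the holonomy of $\cR$ from $\cU$ to $\cD$.

Choose a tame $J$ on $X^*\setminus L$ which has the form of \S\ref{neck} near $L$. Make the vertical annuli of the slab and the leaves of $\cR$ holomorphic, and take $J$ generic elsewhere.

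\step{Step 1: null curves.}
Join the $B_i$ near $L$ into a torus of class $T$ disjoint from $L$. At each $L_i$ the joining annulus can pass on either side, $y>0$ or $y<0$. It meets the non-vertical ends on that side positively. This gives the following rule.

\begin{itemize}
\item[$(*)$] Each top level component $u$ of a building contributes a nonnegative amount to the intersection with $T$. If its ends are vertical, the amount is $\sum_i u\cdot B_i$. Otherwise it exceeds the intersections with the $B_i$, for some choice of sides.
\end{itemize}

Call a curve $V$ \emph{null} if its ends are vertical and $V\cdot B_i=0$ for every $i$. Then $V$ is homologous to a combination $\sum d_iB_i$, up to a sum of rim tori of $L$ which pairs trivially with all $B_i$. Such a sum pairs trivially with every curve $u$ with vertical ends, because the boundary of $u$ is a combination of the boundaries of the $B_i$. Hence
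\begin{equation}\label{pair}
u\cdot V=\sum d_i\,u\cdot B_i,\qquad c_1(V)=0 .
\end{equation}
In particular, null curves have intersection number zero with one another.

By (N1), (N2) and genericity, the simple null curves are disjoint embedded tori and annuli with simple ends. Those contained in the union of the slab and $\cR$ are vertical annuli, leaves or segments of leaves. The annuli among these come in families of dimension at most one. All other null curves are isolated, and the positions of their ends are generic.

Call $d_\ell$ the \emph{weight} of $V$. For a torus it is the area. For an annulus running upwards from $L_i$ to $L_j$ it is the area minus $h_j^*-h_i^*$. So it is a nonnegative integer. Call an annulus of weight zero \emph{short}. Every $B_i$ with $i\ne\ell$ is short.

A \emph{chain} is a sequence of null annuli, each starting at the position where the previous one ends. By genericity, there is no chain of two short annuli. There is also no closed chain of total weight one: the leaves of $\cR$ have weight $n\geq2$, and any other such chain would be a nongeneric coincidence of positions.

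By $(*)$, (N3) and compactness, there are finitely many short annuli, all regular. For the same reasons, the tori of weight one fill a compact set. This set is disjoint from
$$\mathcal Z=L\cup(\text{short annuli}).$$

A short annulus between two tori of the same family has very small area, since the heights are close to zero. We may fix $J$ near the boundary of the slab before choosing the heights. By monotonicity, such an annulus cannot leave the slab, and so it is vertical. This will give (2).

We next normalize $J$ along a short annulus $E$. Consider the solutions of the linearized normal equation which are bounded at both ends in the coordinates $(x,y)$. By automatic transversality \cite{W}, they form a 2--dimensional space, and the nonzero ones vanish nowhere. So they frame the normal bundle. Since $E$ is regular, transport by this frame makes the two curves $c_i,c_j$ at its ends transverse.

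Far out in its ends, $E$ is exponentially close to a vertical annulus, and the frame is exponentially close to a constant one. Cut off these differences, and correct $J$ by an exponentially small amount. Then $E$ is vertical and its frame is constant near $L$. By regularity and compactness, no new short annuli appear. Nothing needs to be changed for annuli lying in leaves or vertical in the slab.

Finally, restore genericity by a small perturbation. Let it vanish to infinite order along $\mathcal Z$, and let it be zero near $L$, on $\cR$, and on the vertical annuli of the slab which join two tori.

\step{Step 2: curves which avoid $\mathcal Z$.}
Call an embedded closed curve in class $A$ \emph{ample} if, at each of its points, the map from the universal curve to $\mathbb P(TX^*)$ is a submersion.

Suppose this fails at a point $z$. Then the normal operator restricted to sections vanishing to second order at $z$ has a nonzero cokernel element $\eta$. This operator has index $2k-4$. Varying the normal derivative of $J$ adds to it an arbitrary antilinear term on an open set. By unique continuation, the quadruples $(J,C,z,\eta)$ therefore form a Banach manifold. Its projection to the space of $J$ has index
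$$(2k+2)-(2k-4)=6.$$
So for generic $J$, the non-ample curves which meet the region of perturbation form a set of dimension at most $5$. They do not pass through $k-2$ generic points of that region.

\begin{claim}
Let $x$ lie neither on $\mathcal Z$ nor on a torus of weight one. Then an ample curve in class $A$ passes through $x$ and is disjoint from $\mathcal Z$.
\end{claim}

The point $x$ need not be generic, so we fix the other constraints in advance. Choose annuli $B^1,\dots,B^m$ of the wall over one arc of $c_\ell$. Take $m$ odd and so large that, for reasons of area, a building in class $A$ contains fewer than $m/2$ of them.

A \emph{data set} consists of $k-2$ points and a loop $\gamma$, all outside the slab and $\cR$, and a number $\nu\in(0,1)$. Choose six data sets, generically together with $J$. Their points and loops miss all null curves.

Fix one data set and stretch the neck, with small generic perturbations. Let $\phi_j$ be the average of $\lambda_C$ over the middle third of $B^j$. By the sweeping principle, at each stage there is a curve through $x$ and the $k-2$ points, meeting $\gamma$, for which the median of the $\phi_j$ is $\nu$ modulo $\Z$. Pass to a limit building.

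Suppose that the top level meets the open wall only in components which are annuli of the wall. A path across the wall can be pushed off those components. So all $\phi_j$ for which $B^j$ is not a component are eventually equal to the same integer. They form a majority, contrary to $\nu\notin\Z$.

Hence some component $u$ meets an annulus of the wall without covering it. Since $A\cdot T=1$, rule $(*)$ has three consequences:
\begin{itemize}
\item all ends of the building are vertical;
\item $u$ is simple, with $u\cdot B_\ell=1$ and $u\cdot B_i=0$ for $i\ne\ell$;
\item every other nonconstant top level component covers a null curve.
\end{itemize}
Let $d$ be the total weight of these other components. By \eqref{pair} and (N2),
$$\operatorname{ind}u\le c_1(u)+u\cdot u=2k-2d .$$

The $k-2$ points and $\gamma$ impose $2k-3$ conditions on $u$. If no $B^j$ is a component, the value of the median imposes one more: $u$ meets one of the $B^j$ at a height determined by $\nu$. This applies in particular when $d=0$. Thus $d\le1$, and the possibilities are as follows.

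\smallskip
(a) \emph{$d=0$ and $u$ is closed.} There are no other components, since the boundaries of short annuli cannot cancel. So $u$ is a curve in class $A$ through $x$. If it is embedded, it is ample, and it misses the short annuli by \eqref{pair}. This is the desired outcome. If it is not embedded, its index is at most $2k-2$.

(b) \emph{$d=0$ and $u$ has ends.} Here $x\in u$, as $x\notin\mathcal Z$. By (N3), an end of $u$ has the same position as another end of $u$ or as an end of a short annulus. This is one further condition.

(c) \emph{$d=1$ and $x\in u$.}

(d) \emph{$d=1$ and $x$ lies on the component $V$ of weight one.} By hypothesis, $V$ is an annulus. The chain containing it is not closed, so it terminates on two ends of $u$. Their positions are determined by $V$. For a given $V$, this puts $2k-1$ conditions on a curve of index at most $2k-2$.

\smallskip
In the non-embedded case of (a), and in (b) and (c), the data confine $u$ to countably many families of dimension at most one. These sweep out a set of codimension at least one which contains $x$. Different data sets give different simple curves, since no curve of index at most $2k$ passes through $2k-4$ generic points. So these sets are mutually transverse, and $x$ lies in at most four of them.

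In case (d), the annulus $V$ must belong to a one-parameter family. Each data set allows only countably many values of the parameter, and generically no value is allowed by two. Since $x$ lies on at most one simple null curve, case (d) occurs for at most one data set.

One of the six data sets therefore gives the desired outcome. This proves the claim.

\medskip
Average the currents of integration of the curves near an ample curve $C$, using a smooth bump measure. The result is a smooth closed 2--form supported near $C$. It is nonnegative on all complex lines, and positive on all complex lines at points near $C$.

Let a compact set be disjoint from $\mathcal Z$ and from the tori of weight one. Adding finitely many such averages gives a closed form $\Theta$ which vanishes near $\mathcal Z$, is nonnegative on complex lines, and tames $J$ on that compact set.

\step{Step 3: the local model.}
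Plumb annular neighborhoods of the $c_i$, with one crossing for each short annulus, using the frames of Step 1. This gives an oriented surface $S^+$, which is connected because of the $B_i$ with $i\neq\ell$.

A neighborhood of $\mathcal Z$ is then the product of $S^1$ with a neighborhood of a graph in $\R\times S^+$. The graph consists of the circles $\{h_i^*\}\times c_i$ and vertical segments over the crossings. We use the slab coordinates near $L$, with $\tau$ shifted by $h_i^*-h_i$, and the frames along the annuli. For an annulus lying in a leaf or vertical in the slab, we take coordinates in which the nearby leaves or vertical annuli remain vertical.

Define a function $H$ near the graph as follows. Near $c_i$ and away from the crossings, put $H=\tau-h_i^*$. Consider a crossing of $c_i$ and $c_j$ with $h_i^*<h_j^*$. Let $\eta$ and $\xi$ be the normal coordinates ``$y$'' of $c_i$ and $c_j$. Near this crossing put
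$$H=(\tau-h_i^*)\,\xi^2+(\tau-h_j^*)\,\eta^2+b(\tau),$$
where $b=0$ on $[h_i^*,h_j^*]$ and $b'>0$ elsewhere. Patch these functions with a partition of unity on $S^+$. Then $H$ vanishes on the graph, and $H_\tau>0$ off the segments.

Let $\sigma^+$ be an area form on $S^+$. We check that, for small $\epsilon>0$, the form
$$\om_{\rm loc}=\epsilon\,ds\wedge dH+\sigma^+$$
tames $J$ on a neighborhood of $\mathcal Z$, off $\mathcal Z$.

Near $L_i$, use the frame $\partial_s,\rho\partial_\tau,\partial_x,\rho\partial_y$. In this frame it suffices to have
$$(H_x/\rho)^2+H_y^2\le CH_\tau .$$
This is immediate away from the crossings, since $H$ vanishes on $L_i$. At a crossing, $H_x=2(\tau-h_i^*)\xi\xi_x$, $H_y=O(|\xi|+|\eta|)$ and $H_\tau\ge\xi^2+\eta^2$, which again gives the inequality. The same argument applies at $L_j$.

Along the remaining compact part of a short annulus, put $w=(\xi,\eta)$, and let $v^\perp=dw(v)$ for a tangent vector $v$. The coordinate frame solves the linearized equation. So $J$ preserves the vertical planes up to an error $O(|w|^2)$, and
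\begin{align*}
\om_{\rm loc}(v,Jv)\ge{}& c|v^\perp|^2+c\epsilon|w|^2|v|^2\\
&-C(\epsilon|w|+|w|^2)|v^\perp||v|-C\epsilon|w|^3|v|^2 .
\end{align*}
This is positive for $v\ne0$ and $w\ne0$, if first $\epsilon$ and then $|w|$ is small.

\step{Step 4: the deformation.}
Both $\om_{\rm loc}$ and $\om$ are exact near $\mathcal Z$. For $\om$ this holds because the area of a short annulus is $h_j^*-h_i^*$.

Take a small neighborhood $\cN$ of $\mathcal Z$ whose closure misses the tori of weight one. Choose a closed form which equals $\om$ outside $\cN$ and equals $\om_{\rm loc}$ on a smaller neighborhood. Add a large multiple of a form $\Theta$ which tames $J$ on the shell between the two. The result $\om_1$ tames $J$ off $\mathcal Z$, and equals $\om_{\rm loc}$ near $\mathcal Z$.

Let $\om'$ be a closed form equal to $\epsilon\,ds\wedge d\tau$ near $\mathcal Z$. For small $\delta>0$, the form $\om_\delta=\om_1+\delta\om'$ tames $J$ off $L$, by the estimates of Step 3 with $H$ replaced by $H+\delta\tau$. Along $L$, both $\om_\delta$ and $\om$ have the form of a slab, with increasing height functions. So the straight line between them is a deformation.

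Collapse each short annulus to a circle, using $(s,H,p)$ as coordinates near the image of $\mathcal Z$, where $p\in S^+$. This gives a smooth manifold $X^+$. The form $\om_1$ descends to a symplectic form $\om^+$ on it. Near the image of $\mathcal Z$, this form is that of a straight slab over $S^+$, after shrinking $S^+$.

Let $\chi$ be a cutoff near $\mathcal Z$. Replacing $H$ by $H+\delta\chi\tau$ in the collapse map gives diffeomorphisms $X^*\to X^+$. As $\delta\to0$, they carry $\om_\delta$ to forms converging smoothly to $\om^+$. Identify $X^+$ with $X^*$ by one of them. Then $\om^+$ is a deformation of $\om$, and $L_i$ lies over $c_i$ at height $\epsilon\delta h_i^*$.

This proves (1); the assertion about lifts follows by tracing $B_r$. The crossings in $S^+$ are the short annuli, which gives (2).

The leaves of $\Pi$ and the annuli in (3) are holomorphic off $L$ and vertical near $\mathcal Z$. So they stay symplectic. A leaf meets $\mathcal Z$ in $n$ connected sets, one for each $\mu_j$, and consecutive ones are joined by a segment of weight one. An annulus in (3) meets $\mathcal Z$ only in two connected sets at its ends. So a thin slab over $S^+$ is fenced and satisfies (3).
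\end{proof}

\subsection{Enlarging the slab}

We now lift slabs to the cyclic cover, so that curves in $S$ have homology classes there.

\begin{lem}\label{onto}
After a deformation of $\om$, the manifold $X$ has a fenced slab for which $H_1(S)\to H_1(\Sigma)$ is onto.
\end{lem}

\begin{proof}
Start with the fenced slab in $X'$. Let $V(S)$ be the image of $H_1(S)$ in the finite-dimensional space
$$H_1(\hat X',\hat Q)\cong H_1(\hat X,\hat R).$$
By Lemma \ref{first}, it generates this space over $\Q[t^{\pm1}]$. Apply Lemma \ref{gap} with generators of $H_1(S)$ in both families. Then $V(S^+)\supset V(S)+tV(S)$. So after finitely many steps, $V(S)$ is the whole space.

The leaves of $\Pi$ stay symplectic throughout. The tori $s\times\mu_j$ and the tori in $\Pi$ transverse to $s$ and containing the meridian are rationally null-homologous. So Lemma \ref{collar} applies to $\Pi$ along the whole deformation. Use it to replace $Q$ by $T^2\times D^2$ again. This yields a deformation of $\om$ on $X$, and a slab over the part of $S$ in $X^\circ$, with the $\mu_j$ capped by discs.

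These discs correspond bijectively to the $n$ components of $\hat R$. The first homology of the new surface, relative to the discs, maps onto $H_1(\hat X,\hat R)$. The exact sequences of the two pairs show that the surface is connected and that it carries all of $H_1(\Sigma)$.
\end{proof}

This does not yet give $S$ any genus, because we do not know that the map to $H_1(\Sigma)$ respects intersections. We obtain this from linking numbers.

\begin{lem}\label{genus}
After a further deformation, $X$ has a fenced slab over a surface of genus at least $g$.
\end{lem}

\begin{proof}
Let $x\subset S$ be a simple closed curve, and let $L_x\subset\hat X$ be its torus. This torus bounds a locally finite 3--chain running to $\tau=-\infty$, and another running to $\tau=+\infty$. Intersection with them defines classes $\chi_x^-,\chi_x^+\in H^1(\hat X\setminus L_x)$. Both vanish on the $s$--circles of the slab, which slide to infinity along leaves.

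For a curve $y\subset S$, write $y^\uparrow$ and $y^\downarrow$ for its copies above and below $L_x$. Put $D(x,y)=\chi_x^-(y^\uparrow)$. With universal signs,
\begin{gather*}
\chi_x^-(y^\downarrow)-\chi_x^-(y^\uparrow)=\pm\,x\cdot_Sy,\qquad
\chi_x^+(y^\uparrow)-\chi_x^-(y^\uparrow)=\pm\,x\cdot_\Sigma y,\\
\chi_x^-(y^\downarrow)=\pm\,\chi_y^+(x^\uparrow).
\end{gather*}
The first identity counts meridians. The second holds because the two chains differ by a cycle homologous to $s\times x\times\R$. For the third, the chains running in opposite directions from the two tori meet in a compact 2--chain; integrate $ds$ over its boundary. Consequently
\begin{equation}\label{forms}
D(x,y)=D(y,x)=0\quad\Longrightarrow\quad x\cdot_Sy=\pm\,x\cdot_\Sigma y .
\end{equation}

\begin{claim}
For any fenced slab in $X$, the functionals $D(x,\cdot\,)$ span a space of dimension at most $2G$.
\end{claim}

Fix finitely many curves $x$. Use $J_N$ on most of the slab, keep the leaves of $\cR$ holomorphic, and take $J$ generic elsewhere. The sweeping principle still applies. Indeed, a reducible curve in class $A$ has only one component with nonzero intersection with $T$, and that component has index at most $2k-2$.

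Choose a curve $C$ for which the average of $\lambda_C$ over the middle part of the slab is $1/2$ modulo $\Z$. By Lemma \ref{long}, choose good heights $h_0<h_1<h_2$, with $h_1$ below and $h_2$ above this middle part. Away from the boundary, the three slices project into a union of tiny discs. Let $S_0$ be what remains of $S$ after removing these discs and a boundary collar.

The function $\lambda_C$ is monotone in $\tau$. At a good height it is constant over $S_0$, and its average over the level is close to that constant. So its constants at $h_1$ and $h_2$ differ. Hence the part $C_0$ of $C$ over $S_0$ between these heights has positive degree over $S_0$. The degree is one, since a leaf passes through the slab $n$ times and meets $C$ in $n$ points. Thus $C_0$ is a graph.

Isotope the curves $x$ into $S_0$ and place them at height $h_0$. Their tori then miss $C$. Now $D(x,y)$ is the value of $\chi_x^-$ on the lift of $y$ to $C_0$. These values vanish on those boundary circles of $C_0$ which bound discs in $C$. Filling in these discs gives a subsurface of $C$ with first Betti number at most $2G$. This proves the claim.

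\medskip
A \emph{basis} will mean a family of $2g$ simple closed curves in $S$ which maps to a basis of $H_1(\Sigma)$. We construct a slab with $2G+1$ bases $\mathcal A_i$ such that
$$D(x,y)=0\qquad\text{for }x\in\mathcal A_i,\ y\in\mathcal A_j,\ i<j .$$

Suppose that $\mathcal A_1,\dots,\mathcal A_j$ have been found. Put them in $\cU$, at increasing heights. Let $\cD$ be a copy of $\mathcal A_1$. For a large integer $N$, we have $\chi_x^-(t^Ny)=0$ for all $x\in\cU$ and $y\in\cD$.

Apply Lemma \ref{gap} $N$ times. Between applications, push $\cD$ down through $\cU$ inside the slab. In $\hat X$, each such push changes only the linking between lifts which lie in the same lifted slab. The lift $t^Ny$ reaches the slab of $x$ only at the last application, and it arrives above $x$. So $D(x,y)=0$ in the final slab. The earlier linking numbers are unchanged. Take $\mathcal A_{j+1}=\cD$.

If each $\mathcal A_i$ contained a pair with $D(x_i,y_i)\ne0$, then $(D(x_i,y_j))$ would be a nonsingular triangular matrix of size $2G+1$. This contradicts the claim. So $D$ vanishes on some $\mathcal A_i\times\mathcal A_i$. By \eqref{forms}, the intersection form of $S$ has rank at least $2g$.
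\end{proof}

\section{The main theorem}

\begin{thm}\label{fib}
Let $M$ be as in Theorem \ref{main}. Every symplectic form on $X=S^1\times M$ can be deformed to one for which the fibers of a surface bundle $X\to T^2$ are symplectic.
\end{thm}

\begin{proof}
Take the slab of Lemma \ref{genus}. In $S$ choose $g$ disjoint pairs of curves $a_j,b_j$, each pair crossing once. Apply Lemma \ref{gap} with all these curves in both families.

In the connected surface $S^+$ we obtain two systems $\{a_j^{\cU}\}$ and $\{a_j^{\cD}\}$. By part (2) of the lemma, each consists of disjoint curves with connected complement. By part (3), there are $g$ disjoint hypersurfaces, fibered by symplectic annuli, which leave the top of the slab over the $a_j^{\cD}$ and return to its bottom over the $a_j^{\cU}$.

\step{Step 1: closing up the hypersurfaces.}
Choose a product $\varphi$ of Dehn twists in $S^+$ carrying each $a_j^{\cU}$ to $a_j^{\cD}$, with matching orientations. Perform the corresponding Luttinger surgeries in the lower third of the slab, and call the result $X_\varphi$.

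The manifold $X_\varphi$ again contains a slab over $S^+$. Inside it, the ends of the hypersurfaces can now be joined by an isotopy. This gives disjoint 3--tori $W_1,\dots,W_g$ with connected complement, fibered by symplectic tori of area one. Choose coordinates on the slab in which they are vertical.

We recover $X$ by surgery on Lagrangian tori given by curves in levels of the slab; call these the \emph{surgery tori}. All deformations of $X_\varphi$ below change only $\sigma$ within the slab. So the surgery tori stay Lagrangian, and each deformation gives a deformation of $\om$ on $X$.

On $W_j$, the form $\om$ has period zero on the torus $s\times a_j^{\cD}$. It may have a nonzero period on the torus spanned by $a_j^{\cD}$ and the $\tau$--direction. Let $\alpha_j$ be a Thom form of $b_j^{\cD}$ in $S^+$, and let $\beta(\tau)$ be a bump function. Adding suitable multiples of the forms $\beta(\tau)\,d\tau\wedge\alpha_j$ removes these periods. This is a deformation, and it does not change $K\cdot\om$, since these forms are dual to Lagrangian tori. By Lemma \ref{collar}, we may now assume that $\om$ is a product near each $W_j$.

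\step{Step 2: a ruled surface.}
Cut along the $W_j$ and attach $2g$ caps $T^2\times D^2$. The result $X''$ is closed and connected, with Euler characteristic and signature zero. The manifold $X_\varphi$ is recovered, up to deformation, by summing the central tori of the caps in pairs. The sum formula gives
$$K_{X''}\cdot\om=(2g-2)-2g=-2 .$$

By Theorem \ref{ruled}, $X''$ is an $S^2$--bundle over $T^2$. Its canonical class is $-2$ times the rational class of square zero which meets the spheres once. That class therefore has area one. The tori of the caps have square zero, area one and zero pairing with $K$. So they lie in this class, and each meets every sphere once.

\step{Step 3: a hypersurface in $X$.}
The manifold $X''$ contains a slab over the connected surface $S''$ obtained by cutting $S^+$ along the $a_j^{\cD}$ and attaching discs. Use $J_N$ on most of this slab, and keep the tori of the caps holomorphic.

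Fix one cap torus and a height $h_*$ in the upper third of the slab. Let $C_s$ be the holomorphic sphere through the point $(s,h_*)$ of this torus. These spheres are disjoint, and their union is a hypersurface $S^1\times S^2$.

Let $S_0\subset S''$ be a large connected compact subsurface, inside the region where $J_N$ is used, which contains the discs and the surgery curves. Since $s+iN\tau$ is holomorphic, $ds$ has no zero on a regular slice of $C_s$. A closed component of the slice would thus represent a nonzero multiple of $s$ on a sphere. This is impossible, because the cap torus is a section and so $s\neq0$ in $H_1(X'')$. Therefore, for large $N$, slices at good heights do not reach $S_0$.

Choose good heights $h_0<h_1<h_*<h_2$, with the surgery heights between $h_0$ and $h_1$, and with $h_1,h_2$ close to $h_*$. Between two consecutive ones, $C_s$ is a branched cover of $S_0$. Its degree is the intersection number with the corresponding part of the cap torus. This is zero between $h_0$ and $h_1$, and one between $h_1$ and $h_2$.

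So $C_s$ is a graph over $S_0$ near height $h_*$, and it misses the surgery tori. It meets the caps only in this graph, since it meets each of their tori once.

Over a point of a cap disc, the graphs form an embedded essential circle in an annulus with coordinates $(s,\tau)$. Isotope these circles so that, near the center of each disc, the graph $C_s$ is the constant $(s,h_*)$. After adding a large area form pulled back from the discs, all the graphs remain symplectic.

They now fit together under the symplectic sum. We obtain a hypersurface $Y\subset X_\varphi$, fibered over the circle by symplectic surfaces of genus $g$. It misses the surgery tori, so it persists in $X$.

The projection to $S_0$ trivializes this fibration outside a union of discs, so $Y\cong\Sigma\times S^1$. The periods of $\om$ on tori $S^1\times(\text{loop})$ vanish, because these tori are homologous to Lagrangian tori in the slab. Finally, choose a torus in one of the necks of the sum which misses the surgery tori. It persists in $X$ as a symplectic torus of square zero, meeting $Y$ in one section.

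\step{Step 4: the fibration.}
By Lemma \ref{collar}, make $\om$ a product near $Y$, with this torus a constant section. Cut $X$ along $Y$ and collapse the circles in both boundary components. We obtain a closed symplectic manifold containing two disjoint surfaces $\Sigma_0,\Sigma_\infty$ of genus $g$ with product neighborhoods. The torus becomes a symplectic sphere of square zero, meeting each of them once.

This manifold has Euler characteristic $4-4g$. By Theorem \ref{ruled}, it is an $S^2$--bundle with sections $\Sigma_0$ and $\Sigma_\infty$. Take an almost complex structure which is a product near the sections. Its fibers are symplectic and positively transverse to the sections. A local isotopy makes them agree with the normal discs nearby, keeping them symplectic.

Undoing the cut gives a foliation of $X$ by symplectic cylinders, which is a product near $Y$. The circle action near $Y$ extends to a free action preserving the leaves, because the space of such extensions on an annulus is contractible. By Moser's theorem, we can adjust the foliation in the product collar so that its holonomy preserves an area form on $\Sigma$. This area form defines a closed 2--form $\sigma'$ on $X$ whose kernel is tangent to the leaves. The forms $\om+C\sigma'$ with $C\ge0$ are symplectic.

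Let $\alpha$ be an invariant closed 1--form in the class $[ds]$. Let $\theta$ be the contraction of the average of $\om$ with the generator of the action. Then $\theta$ is closed, and its class is a nonzero multiple of $[d\tau]$. The form $\alpha\wedge\theta$ is positive on the leaves.

After rescaling $\theta$, the pair $(\alpha,\theta)$ defines a surface bundle $X\to T^2$ whose fibers are transverse to the leaves. For large $C$, these fibers are symplectic for $\om+C\sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{fib} and the theorem of Chen and Matveyev \cite[Theorem 1.1 and Remark 2]{CM}, there is a diffeomorphism $h$, homotopic to the identity, such that $h^*\om$ deforms to a canonical form. The class $[h^*\om]=[\om_0]$ lies in the same component of the positive cone as that canonical form. Hence $h^*\om$ deforms to $\om_0$.

These two forms are cohomologous, so they are isotopic by Theorem \ref{gr}(c). Moser's theorem now gives (1). Since $\om_0$ was chosen using only the class of $\om$, part (2) follows.
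\end{proof}

\end{document}
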